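\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[left=1.5cm,right=1.5cm,top=2cm,bottom=2cm,foot=1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\title{Volume Preserving Diffeomorphism Groups of Finite Exponent have Subexponential Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated group of $C^2$ diffeomorphisms of a closed connected manifold of arbitrary dimension, preserving a probability measure. We prove that if $\Gamma$ has finite exponent, then it has subexponential growth. In particular, free Burnside groups of large odd exponent have no faithful volume preserving or symplectic action on such a manifold. We also prove that every finitely generated periodic group of area preserving $C^2$ diffeomorphisms of $S^2$ is finite, with no bound on the orders of its elements. This answers the area preserving case of a question of Ghys and Farb for the sphere.
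\end{abstract}

\section{Introduction}
Torsion in $GL(n,\mathbb C)$ is governed by two classical results. By Jordan's theorem, finite subgroups are abelian up to bounded index. By the theorems of Burnside and Schur, finitely generated periodic subgroups are finite (see \cite[\S 36]{CR} for both).

Here a group is called \emph{periodic} if its elements have finite order, and it has \emph{finite exponent} if these orders are bounded. A finitely generated group has \emph{subexponential growth} if the number of its elements of word length at most $n$ is $e^{o(n)}$.

Ghys asked whether these two results remain true for the diffeomorphism group of a closed manifold. The second question, known as the Burnside problem for diffeomorphisms, was also raised by Farb; see \cite[\S 13]{Fisher}. The first one is now well understood. Csik\'os, Pyber and Szab\'o showed that Jordan's theorem fails for $T^2\times S^2$ \cite{CPS}, and that it holds for every closed manifold if ``abelian'' is weakened to ``nilpotent'' \cite{CPS2}.

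Progress on the second question has depended on low dimension or on special topology. Guelman and Liousse treated homeomorphisms of orientable surfaces other than the sphere and the torus \cite{GL2}, and measure preserving homeomorphisms of the torus \cite{GL1}. Rebelo and Silva \cite{RS} treated symplectomorphisms of certain $4$-manifolds. On the sphere, Conejeros \cite{Conejeros} studied $2$-groups, and Hurtado, Kocsard and Rodr\'iguez-Hertz \cite{HKR} proved that finitely generated groups of smooth area preserving diffeomorphisms are finite if they have finite exponent.

Our main result makes no assumption on the dimension or the topology of the manifold.

\begin{thm}\label{main}
Let $M$ be a closed connected smooth manifold, and let $\Gamma$ be a finitely generated group of $C^2$ diffeomorphisms of $M$ preserving a Borel probability measure. If $\Gamma$ has finite exponent, then it has subexponential growth.
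\end{thm}

The free Burnside group $B(m,N)$ has exponential growth when $m\geq 2$ and $N\geq 665$ is odd \cite{Adian}. Hence it does not embed into the group of volume preserving diffeomorphisms, or of symplectomorphisms, of any such $M$. Since groups of subexponential growth are amenable, it also follows that measure preserving $C^2$ actions of Kazhdan groups of finite exponent have finite image.

Theorem \ref{main} stops short of finiteness. To our knowledge, however, no infinite finitely generated group of finite exponent and subexponential growth has been found. The theorem reduces the volume preserving Burnside problem for finite exponent to the purely algebraic question of whether such groups exist. For the sphere we do obtain finiteness, and we can remove the restriction on the exponent made in \cite{HKR}.

\begin{thm}\label{sphere}
Every finitely generated periodic group of area preserving $C^2$ diffeomorphisms of $S^2$ is finite.
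\end{thm}

The argument of \cite{HKR} starts from Katok's closing lemma, which is not available in higher dimensions because some Lyapunov exponents may vanish. Our main new point, explained in section 2, is that for groups of exponent $N$ no orbit has to be closed. It is enough to find one word which can be repeated $N$ times while it keeps expanding a cone of vectors, and such a word is provided by Poincar\'e recurrence in the space of measurable plane fields.

In section 3 we deduce Theorem \ref{main}. The idea of bounding word growth by applying the pigeonhole principle to elements with slowly growing derivatives comes from \cite{HKR}; we carry it out locally, at a single point of $M$. Section 4 contains the proof of Theorem \ref{sphere}. It follows the strategy of \cite{HKR}, based on Katok's lemma, almost invariant metrics and uniformization, but constructs the metrics in a way that needs no information on the exponent or the growth of the group.

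\section{Lyapunov exponents of groups of finite exponent}

Let $M$ be a closed connected smooth submanifold of $\mathbb R^q$ of positive dimension, with Riemannian distance $d$. For a diffeomorphism $g$ of $M$, denote by $Dg(x)$ the $q\times q$ matrix which equals the differential of $g$ on $T_xM$ and vanishes on the orthogonal complement. Then $D(gh)(x)=Dg(hx)Dh(x)$, and the derivative of the identity is the orthogonal projection $P_x$ onto $T_xM$. All matrix norms are operator norms.

Let $\Gamma$ be a group of $C^2$ diffeomorphisms of $M$, generated by a finite symmetric set $S$ containing $1$. Write $|g|$ for the word length, and put $B_n=\{g\in\Gamma:|g|\leq n\}$. Let $\sigma$ be the left shift on $\Omega=S^{\mathbb Z}$, and define
$$
w_n(\omega)=\omega_{n-1}\cdots\omega_1\omega_0,\qquad T\colon\Omega\times M\to\Omega\times M,\quad T(\omega,x)=(\sigma\omega,\omega_0x).
$$
Thus $T$ is a homeomorphism and $T^n(\omega,x)=(\sigma^n\omega,w_n(\omega)x)$. We omit $\omega$ from $w_n(\omega)$ when it is fixed. We need two standard results of ergodic theory.

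\begin{thm}[Schreiber \cite{Schreiber}, see also the Appendix of \cite{Morris}]\label{subadd}
Let $R$ be a homeomorphism of a compact metric space, and let $f_n$ be continuous functions satisfying $f_{n+k}\leq f_n\circ R^k+f_k$. Then
$$
\lim_{n\to\infty}\frac1n\max f_n=\sup_\nu\ \lim_{n\to\infty}\frac1n\int f_n\,d\nu,
$$
where $\nu$ runs over the ergodic $R$-invariant probability measures.
\end{thm}

\begin{thm}[Oseledets, see \cite{Arnold}]\label{oseledets}
For every $T$-invariant probability measure, there is a $T$-invariant Borel set of full measure on which the limit $\lambda(\omega,x)=\lim\frac1n\log\|Dw_n(x)\|$ exists, and on which there is a measurable equivariant splitting $T_xM=E(\omega,x)\oplus F(\omega,x)$ such that
\begin{itemize}
\item[(i)] $E\neq0$, and $\frac1n\log|Dw_n(x)v|\to\lambda$ uniformly for unit vectors $v\in E$;
\item[(ii)] $\limsup\frac1n\log\|Dw_n(x)|_F\|<\lambda$ (where $F=0$ is allowed).
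\end{itemize}
\end{thm}

Suppose that $\Gamma$ preserves a Borel probability measure $\mu$ on $M$, and set
$$
\ell(g)=\int_M\log^+\|Dg(x)\|\,d\mu(x).
$$
The chain rule and the invariance of $\mu$ give $\ell(gh)\leq\ell(g)+\ell(h)$.

\begin{prop}\label{sublinear}
If $g^N=1$ for all $g\in\Gamma$, then $\max_{g\in B_n}\ell(g)=o(n)$.
\end{prop}

\begin{proof}
Assume the contrary. Theorem \ref{subadd}, applied to the functions $\omega\mapsto\ell(w_n(\omega))$, gives a $\sigma$-invariant probability measure $\nu$ on $\Omega$ with $\lim\frac1n\int\ell(w_n)\,d\nu>0$. The product $\nu\times\mu$ is $T$-invariant, so Theorem \ref{oseledets} applies to it. By bounded convergence, $\lambda>0$ on a set of positive measure.

At the points of the Oseledets set where $\lambda>0$, let $\Pi_\omega(x)$ be the orthogonal projection of $\mathbb R^q$ onto $E(\omega,x)$. At all other points put $\Pi_\omega(x)=0$. Then $\omega\mapsto\Pi_\omega$ is a measurable map from $\Omega$ to the \emph{separable} Banach space $L^1(\mu;\mathbb R^{q\times q})$. Apply the Poincar\'e recurrence theorem to the preimages of the members of a countable base of this space. We find that for $\nu$-almost every $\omega$, there is a sequence $n_j\to\infty$ such that
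\begin{equation}\label{recurrence}
\Pi_{\sigma^{n_j}\omega}\longrightarrow\Pi_\omega\quad\text{in }L^1(\mu).
\end{equation}
By Fubini's theorem, we can fix such an $\omega$ for which the set $Z=\{x:\Pi_\omega(x)\neq0\}$ has measure $a>0$.

For $0<\delta<1$, consider the cones
$$
K(x)=\{v\in T_xM\setminus\{0\}:|v-\Pi_\omega(x)v|\leq\delta|v|\}.
$$
Note that $K(x)$ is nonempty exactly when $x\in Z$. For each $x\in Z$, the cone $K(x)$ is disjoint from $F(\omega,x)$ if $\delta$ is small enough. Hence we can fix $\delta$ so that the set
$$
Z'=\{x\in Z:K(x)\cap F(\omega,x)=\emptyset\}
$$
satisfies $\mu(Z\setminus Z')<a/(2N)$.

Let $x\in Z'$. The unit vectors of $K(x)$ form a compact set, so there is $c>0$ such that every $v\in K(x)$ decomposes as $v=e+f$, where $e\in E(\omega,x)$, $f\in F(\omega,x)$, $|e|\geq c|v|$ and $|f|\leq|v|/c$. The vector $Dw_n(x)e$ lies in $E(\sigma^n\omega,w_nx)$ and grows at the exponential rate $\lambda>0$, while the rate of $Dw_n(x)f$ is smaller. Therefore, for all sufficiently large $n$, depending on $x$, the vectors $v'=Dw_n(x)v$ satisfy
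\begin{equation}\label{expansion}
|v'|\geq2|v|\quad\text{and}\quad|v'-\Pi_{\sigma^n\omega}(w_nx)v'|\leq\frac\delta2|v'|\qquad\text{for all }v\in K(x).
\end{equation}
Consider also the condition
\begin{equation}\label{alignment}
\|\Pi_{\sigma^n\omega}(w_nx)-\Pi_\omega(w_nx)\|\leq\frac\delta2.
\end{equation}
As $w_n$ preserves $\mu$, the set where \eqref{alignment} fails has the same measure as $\{y:\|\Pi_{\sigma^n\omega}(y)-\Pi_\omega(y)\|>\delta/2\}$. By \eqref{recurrence}, this measure tends to $0$ along the sequence $n_j$. Consequently, we can fix $n=n_j$ so that the set $Y$ of those $x\in Z'$ which satisfy both \eqref{expansion} and \eqref{alignment} has
$$
\mu(Z\setminus Y)<a/N.
$$

Put $w=w_n$. If $x\in Y$, then $Dw(x)$ maps $K(x)$ into $K(wx)$ and at least doubles the length of its vectors. In particular, $wY\subset Z$. Using the invariance of $\mu$ again, we can choose a point
$$
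x\in Z\setminus\bigcup_{i=0}^{N-1}w^{-i}(Z\setminus Y).
$$
By induction, each of the points $x,wx,\dots,w^{N-1}x$ belongs to $Y$. Thus $|D(w^N)(x)v|\geq2^N|v|$ for $v\in K(x)$, which contradicts $w^N=1$.
\end{proof}

\section{Words with small derivatives and the growth of the group}

We keep the notation of the previous section. Since the generators are of class $C^2$, there is a constant $C\geq1$ such that for all $y,z\in M$ and $s\in S$,
$$
|y-z|\leq d(y,z)\leq C|y-z|,\qquad\|Ds(y)-Ds(z)\|\leq C\,d(y,z).
$$
Given a word $g=s_n\cdots s_1$ with letters in $S$, put $g_0=1$ and $g_k=s_k\cdots s_1$. We call the word \emph{$L$-tame at $x$} if
$$
\|D(g_kg_i^{-1})(g_ix)\|\leq L\qquad\text{for all }0\leq i,k\leq n.
$$
In this case, the inverse word $s_1^{-1}\cdots s_n^{-1}$ is $L$-tame at $gx$. A standard distortion estimate shows that a tame word is almost linear on a ball whose radius is a fixed negative power of $L$.

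\begin{prop}\label{distortion}
Suppose that $g=s_n\cdots s_1$ is $L$-tame at $x$, where $L\geq\max(n,4C)$. If $d(x,y)\leq L^{-5}$, then
$$
\|Dg(y)-Dg(x)\|\leq L^5d(x,y)\qquad\text{and}\qquad\|Dg(y)\|\leq2L.
$$
\end{prop}

\begin{proof}
We prove both inequalities for $g_k$ by induction on $k$, the case $k=0$ being clear. Put $t=d(x,y)$. For $i<k$, the induction hypothesis gives $\|Dg_i\|\leq2L$ along a minimizing geodesic from $x$ to $y$, so $d(g_ix,g_iy)\leq2Lt$. In the telescoping sum
$$
Dg_k(y)-Dg_k(x)=\sum_{i=1}^k\big[Ds_k(g_{k-1}x)\cdots Ds_{i+1}(g_ix)\big]\big[Ds_i(g_{i-1}y)-Ds_i(g_{i-1}x)\big]\big[Ds_{i-1}(g_{i-2}y)\cdots Ds_1(y)\big],
$$
where empty products are the unit matrix, the three factors have norms at most $L$, $2CLt$ and $2L$ respectively. The norm of the sum is therefore at most $4CnL^3t\leq L^5t\leq1$. This also gives $\|Dg_k(y)\|\leq L+1\leq2L$.
\end{proof}

To pass from a small ball to the whole manifold, we use the rigidity of periodic maps.

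\begin{thm}[Newman \cite{Newman}, see \S III.9 in \cite{Bredon}]\label{newman}
There is $\varepsilon_0>0$ depending only on $(M,d)$ such that every homeomorphism of $M$ of finite order, other than the identity, has an orbit of diameter at least $\varepsilon_0$. Moreover, the fixed point set of such a homeomorphism has empty interior.
\end{thm}

\begin{prop}\label{counting}
Suppose that $g^N=1$ for all $g\in\Gamma$, and put $\kappa=12(q+q^2)$. There is a constant $L_0=L_0(M,S,N)$ with the following property. If $L\geq\max(n,L_0)$ and $x\in M$, then at most $L^\kappa$ elements of $\Gamma$ are represented by words of length $n$ which are $L$-tame at $x$.
\end{prop}

\begin{proof}
Choose $L_0\geq22CN$ so large that the balls of radius at most $L_0^{-5}$ in $M$ are geodesically convex. Let $g$ and $h$ be represented by words as in the statement, and assume that
\begin{equation}\label{close}
d(gx,hx)\leq L^{-10},\qquad\|Dg(x)-Dh(x)\|\leq L^{-10}.
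\end{equation}
We claim that $u=h^{-1}g$ is the identity.

Let $U$ be the closed ball of radius $\rho=L^{-8}$ about $x$. For $y\in U$, Proposition \ref{distortion} and \eqref{close} give
$$
d(gy,hx)\leq2L\rho+L^{-10}\leq3L^{-7},\qquad\|Dg(y)-Dh(x)\|\leq L^{-3}+L^{-10}\leq2L^{-3}.
$$
Applying the same proposition to $h^{-1}$ at $hx$, we get $\|D(h^{-1})(gy)-D(h^{-1})(hx)\|\leq3L^{-2}$ and $d(ux,x)\leq2L^{-9}=2\rho/L$. Since
$$
Du(y)-P_x=\big[D(h^{-1})(gy)-D(h^{-1})(hx)\big]Dg(y)+D(h^{-1})(hx)\big[Dg(y)-Dh(x)\big],
$$
we have $\|Du(y)-P_x\|\leq8/L$. Also $\|P_x-P_y\|\leq C\rho\leq1/L$. Thus the differential of the map
$$
V\colon U\to\mathbb R^q,\qquad V(y)=uy-y,
$$
has norm at most $9/L$. It follows that
\begin{equation}\label{displacement}
|V(y)|\leq\frac{11\rho}{L},\qquad|V(y)-V(z)|\leq\frac{9C}{L}|y-z|\leq\frac{|y-z|}{2N}\qquad\text{for }y,z\in U.
\end{equation}

Take a point $y_0$ with $d(x,y_0)<\rho/2$, and set $y_k=u^ky_0$ and $v_k=V(y_k)=y_{k+1}-y_k$. By the first inequality in \eqref{displacement}, $u$ moves each point of $U$ a distance at most $11C\rho/L\leq\rho/(2N)$, so $y_0,\dots,y_N$ all lie in $U$. The second inequality gives $|v_{k+1}-v_k|\leq|v_k|/(2N)$. Hence
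$$
|v_k-v_0|\leq\Big(\big(1+\tfrac1{2N}\big)^k-1\Big)|v_0|\leq(\sqrt e-1)|v_0|\qquad\text{for }0\leq k<N.
$$
On the other hand, $v_0+\dots+v_{N-1}=0$ because $u^N=1$. As $\sqrt e-1<1$, this forces $v_0=0$. So $u$ fixes an open ball, and $u=1$ by Theorem \ref{newman}. This proves the claim.

The pairs $(gx,Dg(x))$ belonging to the tame words lie in a cube of side $O(L)$ in $\mathbb R^{q+q^2}$. This cube can be divided into $O(L^{11(q+q^2)})$ smaller cubes so that any two pairs in the same small cube satisfy \eqref{close}, where the implied constants depend only on $M$. By the claim, each small cube accounts for at most one element of $\Gamma$. Increasing $L_0$ if necessary, we obtain the stated bound.
\end{proof}

It remains to find a point at which many words are tame.

\begin{proof}[Proof of Theorem \ref{main}.]
Let $\mu$ be the invariant measure, and define
$$
\varphi(g,x)=\log^+\|Dg(x)\|+\log^+\|D(g^{-1})(gx)\|.
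$$
Then $0\leq\varphi(gh,x)\leq\varphi(g,hx)+\varphi(h,x)$ and $\int\varphi(g,x)\,d\mu(x)=\ell(g)+\ell(g^{-1})$. Let $C_1$ be the maximum of $\varphi$ on $S\times M$.

Fix $\varepsilon>0$. By Proposition \ref{sublinear}, there is a positive integer $m$ such that $\int\varphi(g,x)\,d\mu(x)\leq\varepsilon m$ for all $g\in B_m$. Let $n$ be a multiple of $m$. For each $g\in B_n$, choose a word of length exactly $n$ representing it, which is possible since $1\in S$, and put
$$
\Phi_g(x)=\sum_{j=0}^{n/m-1}\varphi\big(g_{(j+1)m}g_{jm}^{-1},\,g_{jm}x\big).
$$
The invariance of $\mu$ gives $\int\Phi_g\,d\mu\leq\varepsilon n$. Hence there is a point $x\in M$ at which the average of $\Phi_g(x)$ over $g\in B_n$ is at most $\varepsilon n$. Then $\Phi_g(x)\leq2\varepsilon n$ for at least half of the elements $g\in B_n$.

Any subword of the chosen word consists of some of the blocks appearing in $\Phi_g$ and at most $2m$ further letters. For these elements $g$, we therefore have
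$$
\varphi(g_kg_i^{-1},g_ix)\leq2\varepsilon n+2mC_1\qquad\text{for all }0\leq i\leq k\leq n.
$$
If $n$ is large, this shows that their words are $L$-tame at $x$ with $L=e^{3\varepsilon n}$, and that $L\geq\max(n,L_0)$. Proposition \ref{counting} yields
$$
|B_n|\leq2e^{3\kappa\varepsilon n}
$$
for all large multiples $n$ of $m$. Since $|B_n|$ is nondecreasing, $\limsup\frac1n\log|B_n|\leq3\kappa\varepsilon$. As $\kappa$ does not depend on $\varepsilon$, the growth of $\Gamma$ is subexponential.
\end{proof}

\section{Almost invariant conformal structures on the sphere}

In this section, $M=S^2\subset\mathbb R^3$ and $\Gamma$ is a finitely generated periodic group of area preserving $C^2$ diffeomorphisms. To prove that $\Gamma$ is finite, we may pass to a subgroup of index at most $2$ and assume that it preserves the orientation. We may also assume that $|S|\geq2$. As the exponent is no longer bounded, Proposition \ref{sublinear} is replaced by an application of the closing lemma.

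\begin{thm}[Katok, a consequence of the Main Lemma in \cite{Katok}]\label{katok}
Let $f$ be a $C^2$ diffeomorphism of a closed manifold, and let $\nu$ be an ergodic invariant probability measure with no zero Lyapunov exponents. Then every neighborhood of the support of $\nu$ contains a hyperbolic periodic orbit of $f$.
\end{thm}

The next step is due to Hurtado, Kocsard and Rodr\'iguez-Hertz \cite{HKR}. We include the argument to make clear that it uses only periodicity.

\begin{prop}\label{derivatives}
We have $\max\{\|Dg(x)\|:g\in B_n,\ x\in S^2\}=e^{o(n)}$.
\end{prop}

\begin{proof}
Otherwise, Theorem \ref{subadd} applied to $\log\|Dw_n(x)\|$ gives an ergodic $T$-invariant measure $\nu$ whose top exponent $\lambda$ is positive. As area is preserved, the other exponent is $-\lambda$.

Identify $(\Omega,\sigma)$ with a horseshoe, that is, with a locally maximal hyperbolic set of a smooth diffeomorphism $h$ of a closed surface $\Sigma$. The sets $\{\omega:\omega_0=s\}$ are disjoint and compact, and every $s\in S$ is isotopic to the identity \cite{Smale}. Using these isotopies and bump functions on $\Sigma$, we can extend $T$ to a $C^2$ diffeomorphism of $\Sigma\times S^2$ of the form $f(z,x)=(h(z),\psi_z(x))$. The exponents of $\nu$ for $f$ are $\pm\lambda$ and the two nonzero exponents of the horseshoe.

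By Theorem \ref{katok} and local maximality, $f$ has a hyperbolic periodic point $(\omega,x)$ in $\Omega\times S^2$. If its period is $n$, then $w_n(\omega)$ fixes $x$, and its differential on $T_xS^2$ has no eigenvalue of modulus $1$. This is impossible for a map of finite order.
\end{proof}

\begin{prop}\label{quasiconformal}
For every $\varepsilon>0$, there is a homeomorphism $\phi$ of $S^2$ such that $\phi g\phi^{-1}$ is $e^{4\varepsilon|g|}$-quasiconformal for all $g\in\Gamma$.
\end{prop}

\begin{proof}
A weighted sum of pulled back metrics need not converge if $\Gamma$ has exponential growth. Following Rota and Strang \cite{RotaStrang}, we take a supremum instead, and put
$$
\|v\|_x=\sup_{g\in\Gamma}e^{-\varepsilon|g|}|Dg(x)v|\qquad\text{for }v\in T_xS^2.
$$
By Proposition \ref{derivatives}, all terms outside a fixed finite subset of $\Gamma$ are dominated by the term $g=1$. So this is a continuous family of norms, and for $s\in S$ it satisfies
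$$
e^{-\varepsilon}\|v\|_x\leq\|Ds(x)v\|_{sx}\leq e^{\varepsilon}\|v\|_x.
$$

We turn these norms into a Riemannian metric by a version of the Binet--Legendre construction \cite{MT}. Let $K_x\subset T_x^*S^2$ be the unit ball of the dual norm, and set
$$
Q_x(v)=\int_{K_x}\xi(v)^2\,d\xi,
$$
where $d\xi$ is the Lebesgue measure determined by the invariant area form. The transpose of $Ds(x)$ preserves this measure and maps $K_{sx}$ onto a set lying between $e^{-\varepsilon}K_x$ and $e^{\varepsilon}K_x$. Hence
$$
e^{-4\varepsilon}Q_x(v)\leq Q_{sx}(Ds(x)v)\leq e^{4\varepsilon}Q_x(v).
$$
Thus each generator changes $Q$-lengths by a factor between $e^{-2\varepsilon}$ and $e^{2\varepsilon}$, and has dilatation at most $e^{4\varepsilon}$ with respect to the continuous metric $Q$. By the measurable Riemann mapping theorem \cite{AB}, there is a quasiconformal homeomorphism $\phi$ carrying the conformal class of $Q$ to the standard one. It has the required property.
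\end{proof}

We shall let $\varepsilon$ tend to $0$, using the following compactness property.

\begin{thm}[see Gehring and Martin \cite{GM}]\label{convergence}
Every sequence of $K$-quasiconformal homeomorphisms of $S^2$ has a subsequence which either converges uniformly to a $K$-quasiconformal homeomorphism, or converges to a constant $a$ locally uniformly on $S^2\setminus\{b\}$, for some points $a,b\in S^2$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{sphere}.]
Let $\phi_j$ be given by Proposition \ref{quasiconformal} for $\varepsilon=1/j$. Write $g^{(j)}=\phi_jg\phi_j^{-1}$, and let $\mu_j$ be the image of the normalized area measure under $\phi_j$. It is invariant under every $g^{(j)}$. A probability measure on $S^2$ without atoms can be moved by a M\"obius transformation so that its center of mass in $\mathbb R^3$ is $0$ \cite{DE}, so we may assume this of each $\mu_j$.

Passing to a subsequence, we may also assume that $\mu_j$ converges weakly to a measure $\mu_\infty$, and that for each $g\in\Gamma$, the sequence $g^{(j)}$ converges in one of the two ways described in Theorem \ref{convergence}. The elements for which the first alternative holds form a subgroup $\Gamma_0$. Their limits are orientation preserving and $1$-quasiconformal, so we get a homomorphism
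$$
\theta\colon\Gamma_0\to PSL(2,\mathbb C),\qquad\theta(g)=\lim_{j\to\infty}g^{(j)}.
$$
If $\theta(g)=1$, then the finitely many powers of $g^{(j)}$ all converge uniformly to the identity, and $g=1$ by Theorem \ref{newman}. Thus $\theta$ is injective.

We show that $\Gamma_0$ has index at most $2$. Let $g\notin\Gamma_0$, and let $a,b$ be the corresponding points. If $a\neq b$, then for large $j$ the map $g^{(j)}$ sends a small closed disc about $a$ into its interior, which a map of finite order cannot do. Hence $a=b$. For any small open disc $U$ about $a$, we then have $g^{(j)}(S^2\setminus U)\subset U$, and so $\mu_j(U)\geq1/2$, for all large $j$. It follows that $\mu_\infty(\{a\})\geq1/2$. Since the center of mass of $\mu_\infty$ is $0$, this is possible only if
$$
\mu_\infty=\tfrac12(\delta_a+\delta_{-a}).
$$
In particular, the pair $\{a,-a\}$ does not depend on $g\notin\Gamma_0$. Fix a hemisphere $H$ centered at one of these two points. Then $\mu_j(H)\to1/2$. For large $j$, the map $g^{(j)}$ sends one of the sets $H$ and $S^2\setminus H$ into the other. As it preserves $\mu_j$, it interchanges them up to sets whose measure tends to $0$. Therefore
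\begin{equation}\label{swap}
\mu_j(g^{(j)}H\cap H)\to0\qquad\text{for every }g\notin\Gamma_0.
\end{equation}
If $g,h\notin\Gamma_0$, then interchanging twice gives $\mu_j((g^{-1}h)^{(j)}H\cap H)\to1/2$. By \eqref{swap}, this implies $g^{-1}h\in\Gamma_0$, so the index is indeed at most $2$.

Consequently, $\Gamma_0$ is a finitely generated periodic group which embeds into $PSL(2,\mathbb C)\subset GL(3,\mathbb C)$. It is finite by Schur's theorem, and hence so is $\Gamma$.
\end{proof}

\end{document}
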